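\documentclass[aps]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\sech}{{\rm sech}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\tc}{\tilde c}

\begin{document}

\title{Internal modes and asymptotic stability in deformed sine-Gordon models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the kinks in the three families of deformed sine-Gordon models of Bazeia, Losano, Malbouisson and Menezes. We first prove that a kink of a general scalar field model, at rest or moving, is asymptotically stable under small finite-energy perturbations if it has no threshold resonance and its internal modes, if any, obey the Fermi golden rule at the second harmonic. This removes the repulsivity hypothesis of earlier criteria, which fails in large parts of the three families. We then count the internal modes exactly, for every parameter and sector. Apart from the sine-Gordon case and at most a discrete set of exceptions, all the one-kink solutions are asymptotically stable. The two-kink solutions are unstable.
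\end{abstract}
\maketitle

\section{Introduction}
\label{s1}

The sine-Gordon equation and its relatives describe domain walls and other localized structures in field theory and condensed matter \cite{ms}. The deformation procedure \cite{dd1} produces many such models together with their static solutions. In Ref.~\cite{blmm} it gave three families, called types I, II and III, with explicit linearly stable kinks and, for type III, two-kinks. That work left open whether the kinks have internal modes, a question usually treated by perturbation around an integrable model \cite{kpcp}. It did not address their nonlinear dynamics.

A perturbed kink between nondegenerate minima stays close to a translate of itself \cite{hpw}. It is asymptotically stable if the perturbation also leaves its neighborhood. For finite-energy perturbations this is false in the sine-Gordon model, because of wobbling kinks \cite{segur,kmmv}. It is known for localized data and potentials that are very flat near the minima \cite{kk}, and for odd perturbations in several symmetric models \cite{kmm,km,cm}. For general finite-energy perturbations, Kowalczyk, Martel, Mu\~noz and Van Den Bosch \cite{kmmv} treat kinks with no internal mode, and Chen, Li and Yang \cite{cly} have recently treated kinks with one. Both works assume that the Schr\"odinger potential left after removing the bound states by Darboux transformations is repulsive, that is, monotonic or with a single hump. Ref.~\cite{cly} also reports a preprint of Kowalczyk and Martel on moving kinks with several internal modes. We have not seen it, so we cannot compare hypotheses, and we claim no priority for allowing several modes.

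Repulsivity is not a spectral property, and we will see that it fails for deformed models arbitrarily close to sine-Gordon. Here we show that it is not needed. Our criterion has the conclusion of the main theorems of Refs.~\cite{kmmv,cly} under weaker hypotheses, and it also allows the limited smoothness that some deformed potentials have at their minima. To apply it we find the number of internal modes of all the one-kink solutions of Ref.~\cite{blmm}, without perturbation theory.

In Sec.~\ref{s2} we state and prove the criterion, and we relate the spectrum of a kink to the deformation function. Sec.~\ref{s3} deals with the three families in turn, and Sec.~\ref{s4} collects the conclusions and what remains open.

\section{Generalities}
\label{s2}

We consider a real scalar field in $(1,1)$ dimensions, with equation of motion
\be\label{em}
\ddot\chi-\chi''+V'(\chi)=0 .
\ee
Let $\chi_-<\chi_+$ be adjacent zeros of $V\ge0$. Our first hypothesis is the following.

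\smallskip\noindent
(A) $V$ is $C^2$ near $[\chi_-,\chi_+]$, and $V''(\chi_\pm)=m_\pm^2>0$. Away from $\chi_\pm$ it is $C^3$, with $|V'''(\chi)|\le C\min_\pm|\chi-\chi_\pm|^{\,\sigma}/\min_\pm|\chi-\chi_\pm|$ for some $0<\sigma\le1$.
\smallskip

Let $K(x)$ be the increasing kink that joins $\chi_\pm$. Its fluctuations are governed by
\be
H=-\frac{d^2}{dx^2}+U(x),\qquad U=V''(K),
\ee
and $U\to m_\pm^2$ exponentially. The continuum starts at $m^2$, with $m=\min(m_-,m_+)$. Below it lie the zero mode $K'$ and finitely many internal modes $Y_j$, possibly none, with simple eigenvalues $0<\lambda_1^2<\lambda_2^2<\dots<m^2$. We take the $Y_j$ real and normalized. The other two hypotheses are these.

\smallskip\noindent
(B) There is no threshold resonance: $H\eta=m^2\eta$ has no bounded solution $\eta\ne0$.

\smallskip\noindent
(C) If there are internal modes, then $V$ is $C^3$, and for each $j$ we have $2\lambda_j>m$ and the Fermi golden rule \cite{sw}
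\be\label{fgr}
\Gamma_j=\int V'''(K)\,Y_j^2\,g_j\,dx\ne0
\ee
for some bounded solution of $Hg_j=4\lambda_j^2g_j$.
\smallskip

For $|c|<1$ we write $\gamma=(1-c^2)^{-1/2}$, $K_c(x)=K(\gamma x)$ and ${\bf K}_c=(K_c,-cK_c')$. The stability criterion reads as follows.

\smallskip\noindent
{\it Assume {\rm (A)}, {\rm (B)} and {\rm (C)}, and let $|c_0|<1$. If $\delta=\|(\chi,\dot\chi)|_{t=0}-{\bf K}_{c_0}\|_{H^1\times L^2}$ is small enough, there are a velocity $c_+=c_0+O(\delta)$ and a $C^1$ position $X(t)$ such that, as $t\to\infty$,
\be\label{main}
\dot X(t)\to c_+,\qquad (\chi,\dot\chi)(t,\,\cdot+X(t))\to{\bf K}_{c_+}
\ee
in $H^1\times L^2$ of every bounded interval.}
\smallskip

We call such a kink asymptotically stable. The proof uses several known ideas. The large-scale virial estimate and the treatment of its nonlinear term come from Refs.~\cite{kmm4,kmmv}, and the functional that detects the damping from Ref.~\cite{km}. The use in the virial functional of a velocity corrected through the momentum is due to Ref.~\cite{cly}, following Ref.~\cite{martel}. Repulsivity enters Refs.~\cite{kmmv,cly} through a second virial estimate. We replace that step by a smoothing estimate for the cut-off field, as Cuccagna and Maeda did for even solutions of the nonlinear Schr\"odinger equation \cite{cmnls}. The work is to do this for a kink with varying velocity and possibly unequal masses.

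Until the end of the proof, $\|\cdot\|$ is the $L^2$ norm in $x$, and $|v|^2=v_1^2+v_1'^2+v_2^2$ for a pair $v=(v_1,v_2)$. The symbol $o(1)$ tends to zero with $\delta$, uniformly in time.

\medskip\noindent{\it Modulation.}
The solution is global and stays within $O(\delta)$, in $H^1\times L^2$, of the translates of ${\bf K}_{c_0}$. This is Theorem 1 of Ref.~\cite{kmmv}, which by Remark 2.1 there needs only $V\in C^2$; see also Ref.~\cite{hpw}. Let $U_c(x)=U(\gamma x)$ and
\be
A_c=\begin{pmatrix}c\,\partial_x&1\\ \partial_x^2-U_c&c\,\partial_x\end{pmatrix},\qquad
\Omega(u,v)=\int(u_1v_2-u_2v_1)\,dx ,
\ee
so that $\Omega(A_cu,v)=-\Omega(u,A_cv)$. We define $T=\partial_x{\bf K}_c$, $D=\partial_c{\bf K}_c$ and
\be
e_j=\big(e_{j1},\,(i\lambda_j/\gamma-c\,\partial_x)e_{j1}\big),\qquad e_{j1}=e^{-i\lambda_j\gamma cx}\,Y_j(\gamma x).
\ee
They obey $A_cT=0$, $A_cD=-T$ and $A_ce_j=i(\lambda_j/\gamma)e_j$. The only nonzero pairings among $T,D,e_j,\bar e_j$ are $\Omega(D,T)=\gamma^3\|K'\|^2$ and $\Omega(\bar e_j,e_j)=2i\lambda_j$. We denote any of these vectors by $b_c$. The implicit function theorem gives $C^1$ functions $X(t),c(t),z_j(t)$ such that
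\be\label{dec}
(\chi,\dot\chi)(t,\cdot+X)={\bf K}_c+\sum_j(z_je_j+\bar z_j\bar e_j)+v,\qquad \Omega(v,b_c)=0\ \text{ for all } b_c,
\ee
with $|c-c_0|+|z|+\|\,|v|\,\|\lesssim\delta$.

We fix the weight $\rho=\sech(\kappa x)$, with $\kappa$ so small that $(1+|x|)(K_c')^\sigma$, the $b_c$, and the derivatives of $b_c$ used below are $O(\rho^4)$. The nonlinearity $N(w)=V'(K_c+w)-V'(K_c)-U_cw$ satisfies
\be\label{N}
|N(w)|\lesssim|w|^{1+\sigma},\qquad (1+|x|)\,K_c'\,|N(w)|\lesssim\rho^4w^2 .
\ee
The first bound holds because $V''$ is H\"older continuous. For the second, the distance from $K_c$ to the nearest minimum is comparable to $K_c'$. We use Taylor's formula if $|w|$ is below half this distance, and the first bound otherwise; both give $|N|\lesssim(K_c')^{\sigma-1}w^2$. When there are internal modes we have $\sigma=1$.

With $\Xi=\sum_j(z_je_{j1}+{\rm c.c.})$, Eq.~\eqref{em} becomes
\be\label{veq}
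\dot v=A_cv+(\dot X-c)v'-\big(0,N(v_1)\big)+r ,
\ee
where
\begin{align}
r&=r^0+\sum_j\Big[z_j\big((\dot X-c)\partial_x-\dot c\,\partial_c\big)e_j+{\rm c.c.}\Big]-\big(0,N(\Xi+v_1)-N(v_1)\big),\\
r^0&=(\dot X-c)T-\dot cD-\sum_j\big[(\dot z_j-i\lambda_jz_j/\gamma)e_j+{\rm c.c.}\big].
\end{align}
We set
\be
\mu=|\dot X-c|+|\dot c|+\sum_j|\dot z_j-i\lambda_jz_j/\gamma|,\qquad \fn^2=|z|^4+\int\rho|v|^2dx .
\ee
Differentiating $\Omega(v,b_c)=0$ gives $\Omega(r^0,b_c)=\Omega\big((0,N(\Xi+v_1)),b_c\big)+O(\delta\mu)$. Since $\Omega$ is nondegenerate on the $b_c$, Eq.~\eqref{N} yields $\mu\lesssim|z|^2+\int\rho v_1^2$. We also have $N(\Xi+v_1)-N(v_1)=N(\Xi)+O(|\Xi v_1|)$. Therefore
\be\label{rb}
\mu+\|\rho^{-2}|r|\,\|\lesssim|z|^2+\delta\fn\lesssim\fn,\qquad
\big\|\rho^{-2}\big|r-r^0+\big(0,\tfrac12V'''(K_c)\Xi^2\big)\big|\,\big\|=o(1)\,\fn .
\ee

\medskip\noindent{\it Conservation laws.}
Let $F=V(K_c+v_1)-V(K_c)-V'(K_c)v_1$ and $F_v=\partial F/\partial v_1$, and let
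\be
\fp=v_2v_1',\qquad \fe=\tfrac12(v_2^2+v_1'^2)+F,\qquad \nabla_t=\partial_t-\dot X\partial_x .
\ee
The explicit derivatives of $F$ in $x$ and $c$ are $K_c'N(v_1)$ and $(\partial_cK_c)N(v_1)$. Thus Eqs.~\eqref{N} and \eqref{veq} give
\begin{align}
\nabla_t\fp&=(\fe-2F)'+{\cal R}, & \nabla_t(v_1v_2)&=v_2^2-v_1'^2-v_1F_v+\tfrac12(v_1^2)''+{\cal R},\nonumber\\
\nabla_t\fe&=\fp'+{\cal R}, & \nabla_t(v_1^2)&=2v_1v_2+{\cal R},\label{laws}
\end{align}
where each ${\cal R}$ is $O(\rho^4v_1^2+|r||v|)$. For finite-energy solutions these hold as distributions, as one sees by mollifying Eq.~\eqref{veq} in $x$. By Eq.~\eqref{rb},
\be\label{Rb}
\int(1+|x|)|{\cal R}|\,dx\lesssim\int\rho v_1^2\,dx+(|z|^2+\delta\fn)\,\fn\lesssim\fn^2 .
\ee

The momentum of ${\bf K}_c$ is $P(c)=-c\gamma\|K'\|^2$. We define the corrected velocity $\tc(t)$ by
\be
P(\tc)=\int\dot\chi\chi'\,dx-\int\fp\,dx .
\ee
The first integral is conserved. When we expand it with Eq.~\eqref{dec}, the linear term vanishes because $v$ and $e_j$ are $\Omega$-orthogonal to $T$. Hence $P(\tc)-P(c)=O(|z|^2+|z|\fn)$, and with Eqs.~\eqref{rb}--\eqref{Rb} we get
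\be\label{ct}
|\tc-c|+|\dot X-\tc|\lesssim\fn,\qquad |d\tc/dt|\lesssim\fn^2 .
\ee

\medskip\noindent{\it Estimates at large scale.}
For $0<\varepsilon\le1/4$ let
\be
\zeta=\rho^\varepsilon,\qquad \omega=1-\tc^2,\qquad w=\zeta v_1,\qquad d=\zeta(v_1'+\tc v_2)+\omega\zeta'v_1 .
\ee
All time integrals below run over an arbitrary interval $[0,t_*]$. We define
\be
\cZ^2=\int|z|^4dt,\quad \cL^2=\iint\rho v_1^2,\quad \cD^2=\iint d^2,\quad
\cB=\cZ+\cL+\cD,\quad \cX^2=\cZ^2+\cD^2+\iint\zeta^4|v|^2 .
\ee
Note that $\cB\lesssim\cX$ and $\int\fn^2dt\le\cX^2$. We will choose a large radius $R$, then $\varepsilon$, and then $\delta$. The constants in $\lesssim$ depend on none of these, nor on $t_*$. We write $\cE$ for any quantity bounded by $C(R,\varepsilon)\,[\delta+o(1)\cX]$. The goal is to show that $\cX\le\cE$.

Take the weight $\varrho=\rho$ or $\varrho=\zeta^4$, and integrate the law for $v_1v_2$ against it. Since $|\tc|<1$, the form $v_2^2-v_1'^2+C(v_1'+\tc v_2)^2$ is positive definite for large $C$. Moreover $|\varrho'|+|\varrho''|\lesssim\varrho$ and $\varrho(v_1'+\tc v_2)^2\lesssim d^2+\varrho v_1^2$. Young's inequality and Eq.~\eqref{rb} then give
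\be\label{en}
\iint\varrho|v|^2\lesssim\cD^2+\cZ^2+\iint\varrho v_1^2+\cE^2,\qquad\text{and so}\qquad \int\fn^2dt\lesssim\cB^2+\cE^2 .
\ee

The quantity $d$ is nearly a derivative of $w$. By the first component of Eq.~\eqref{veq},
\be
\tilde d\equiv\omega w'+\tc\,\dot w=d+\tc\,\zeta\big[(\dot X-\tc)v_1'+r_1\big],\qquad \iint\tilde d^{\,2}\lesssim\cB^2+\delta^2\cX^2 .
\ee
For $l\ge2$, the function $P_l(x)=\int|w|^ldt$ therefore obeys
\be\label{Pl}
P_l'=l\int|w|^{l-2}w\,\frac{\tilde d}{\omega}\,dt-\Big[\frac{\tc}{\omega}|w|^l\Big]_0^{t_*}+\int\frac{d}{dt}\Big(\frac{\tc}{\omega}\Big)|w|^l\,dt .
\ee
For $l=2$ the last two terms have $L^1$ norm $O(\delta^2+\delta^2\cX^2)$, by Eq.~\eqref{ct}. On $|x|\le x_1$ the first term has $L^1$ norm at most $C(x_1\sup P_2\iint\tilde d^{\,2})^{1/2}$, with the supremum taken on that interval. Since $\min_{|x|\le1}P_2\lesssim\cL^2$, we find
\be\label{hardy}
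P_2(x)\lesssim(1+|x|)(\cB+\cE)^2 .
\ee
As $\iint\zeta^4v_1^2=\int\zeta^2P_2\,dx$, Eqs.~\eqref{en} and \eqref{hardy} imply
\be\label{XB}
\cX\lesssim\varepsilon^{-1}\cB+\cE .
\ee
For $l=2+\sigma$ we multiply Eq.~\eqref{Pl} by $\int_0^x\zeta^{-\sigma}$, which is bounded by $C(\varepsilon)\zeta^{-\sigma}$, and integrate by parts. Let ${\cal Q}=\int\zeta^{-\sigma}P_l\,dx=\iint\zeta^2|v_1|^{2+\sigma}$. Using $|v_1|\lesssim\delta$ and the Cauchy--Schwarz inequality we get ${\cal Q}\le C(\varepsilon)[\delta^{\sigma/2}{\cal Q}^{1/2}\cX+\delta^2+\delta^2\cX^2]$, that is,
\be\label{cubic}
\iint\zeta^2|v_1|^{2+\sigma}\le\cE^2 .
\ee

We now take $\Phi=\int_0^x\zeta^2$ and the virial functional
\be
I=\int\Big[\Phi\,(\fp+\tc\,\fe)+\frac\omega2\Phi'v_1v_2-\frac{\omega\tc}{4}\Phi''v_1^2\Big]dx,\qquad |I|\le C(\varepsilon)\delta^2 .
\ee
In $\dot I$, the derivative of $\tc$ contributes at most $C(\varepsilon)\delta^2\fn^2$. Replacing $\dot X$ by $\tc$ costs $C\fn\int\zeta^2|v|^2\lesssim\delta\fn\|\zeta^2|v|\,\|$. Both have time integral $\cE^2$. Up to these terms and those bounded by Eq.~\eqref{Rb}, the laws \eqref{laws} give
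\begin{align}
\dot I&\simeq-\int\zeta^2(v_1'+\tc v_2)^2-\omega\tc\int\Phi''v_1v_2+\frac{\omega(1+\tc^2)}4\int\Phi'''v_1^2+\omega\int\zeta^2\big(F-\tfrac12v_1F_v\big)\nonumber\\
&=-\int d^2-\frac{\omega^2}2\int(\ln\zeta)''w^2+\omega\int\zeta^2\big(F-\tfrac12v_1F_v\big).
\end{align}
Here $(\ln\zeta)''=-\varepsilon\kappa^2\rho^2$ and $|F-\frac12v_1F_v|\lesssim|v_1|^{2+\sigma}$. We integrate in time and use Eqs.~\eqref{Rb}, \eqref{en} and \eqref{cubic}, to get $\cD^2\lesssim\cL^2+\cZ(\cB+\cE)+\cE^2$. Hence
\be\label{vir}
\cB\lesssim\cL+\cZ+\cE .
\ee

\medskip\noindent{\it A linear estimate.}
This is the only step that uses (B). In it $\gamma=\gamma(c_0)$ and $\|f\|_*=\int(\int|f|^2dt)^{1/2}dx$. Let $W(t)\in H^1\times L^2$ have compact support in $t$, decay exponentially in $x$, and solve $\dot W-A_{c_0}W=(f_1,f_2+f_3')$ for all real $t$. We claim that
\be\label{lin}
\|W_1\|_{L^2(t\in\mathbb R,\,|x|\le R)}\le C_R\Big(\sum_i\|f_i\|_*+\sum_b\|\Omega(W,b_{c_0})\|_{L^2_t}\Big).
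\ee
After a Fourier transform in time, $\partial_t\to i\tau$, we have $\hat W_2=(i\tau-c_0\partial_x)\hat W_1-\hat f_1$. Writing $\hat W_1=e^{-i\gamma^2c_0\tau x}\eta(\gamma x)$ and $E=\gamma^2\tau^2$, we find
\be\label{four}
e^{-i\gamma^2c_0\tau x}\,[(H-E)\eta](\gamma x)=(i\tau-c_0\partial_x)\hat f_1+\hat f_2+\hat f_3' .
\ee

Let $\eta_\pm$ be the Jost solutions of $H\eta=E\eta$, with $\eta_\pm\sim e^{\pm ik_\pm x}$ at $\pm\infty$, where $k_\pm=(E-m_\pm^2)^{1/2}$ is nonnegative or has positive imaginary part. We use the standard consequences of their Volterra equations \cite{dt,ck}. They are continuous in $E$, they obey $|\eta_\pm|+|\eta_\pm'|/(1+|E|^{1/2})\le C_R$ for $\pm x\ge-\gamma R$, and the modulus of their Wronskian is asymptotic to $2E^{1/2}$ for large $E$.

For $E\ge0$ the Wronskian vanishes only at the eigenvalues. At $E=m^2$ this is (B). For $E>m^2$ the conserved currents ${\rm Im}(\bar\eta_\pm\eta_\pm')=\pm{\rm Re}\,k_\pm$ have opposite signs and are not both zero, so $\eta_\pm$ are independent. Thus, outside small discs around the eigenvalues, the Green function satisfies
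\be\label{green}
(1+|E|^{1/2})\,|G_E(x,x')|+|\partial_{x'}G_E(x,x')|\le C_R\qquad(|x|\le\gamma R,\ \ x'\in\mathbb R).
\ee
Since $\eta$ decays, we may integrate Eq.~\eqref{four} against $G_E$. This gives $|\hat W_1(x)|\le C_R\sum_i\|\hat f_i\|_{L^1}$ for $|x|\le R$.

Now consider the disc around an eigenvalue $E_0$, with normalized eigenfunction $Y$. Its boundary lies off the spectrum, so there Eq.~\eqref{green} holds for all $x$. By the maximum principle the same bound holds in the disc for the analytic kernel $G_E-Y(x)Y(x')/(E_0-E)$. Hence $\eta=\eta_0Y+O(\sum_i\|\hat f_i\|_{L^1})$ uniformly in $x$, for some number $\eta_0$. We insert this into
\be
\Omega(\hat W,b)=\int\hat W_1\,(b_2-i\tau b_1-c_0b_1')\,dx+\int\hat f_1b_1\,dx ,
\ee
with $b=D$, $\bar e_j$, $e_j$ for $\tau$ near $0$, $\lambda_j/\gamma$, $-\lambda_j/\gamma$. At these points the coefficient of $\eta_0$ is a nonzero multiple of $\Omega(T,D)$ or $\Omega(e_j,\bar e_j)$. For small discs it follows that $|\eta_0|\lesssim|\Omega(\hat W,b)|+\sum_i\|\hat f_i\|_{L^1}$. Plancherel's theorem and Minkowski's inequality now give Eq.~\eqref{lin}.

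\medskip\noindent{\it Radiation near the kink.}
We apply this to the cut-off field
\be
W=Mv\equiv(\xi v_1,\ \xi v_2-c_0\xi'v_1),\qquad \xi=\zeta^3 .
\ee
The term $c_0\xi'v_1$ is chosen so that the commutator involves derivatives only through $v_1'+c_0v_2$, which is the combination controlled by $d$:
\be
(MA_{c_0}-A_{c_0}M)v=(0,{\cal C}),\qquad {\cal C}=-2\xi'(v_1'+c_0v_2)-(1-c_0^2)\xi''v_1 .
\ee
Indeed, $|{\cal C}|\lesssim\varepsilon\zeta^2|d|+(\varepsilon^2+\varepsilon\rho^2)\zeta^2|w|+\delta\zeta^3|v|$. We use $\|\zeta^2\|\lesssim\varepsilon^{-1/2}$ for the first term and Eq.~\eqref{hardy} for the second, and obtain
\be\label{comm}
\|{\cal C}\|_*\lesssim\varepsilon^{1/2}\cB+\cE .
\ee
On $[0,t_*]$, Eq.~\eqref{veq} gives
\be\label{Weq}
\dot W-A_{c_0}W=(0,{\cal C})+Mr+(f_1,f_2+f_3').
\ee
The $f_i$ collect the terms with $\dot X-c_0$, $U_c-U_{c_0}$ and $N(v_1)$. They are $O(\delta^\sigma\zeta^3|v|)$, so $\|f_i\|_*\le\cE$. By Eq.~\eqref{rb}, $\|Mr\|_*\lesssim\cZ+\cE$. Finally $|1-\xi|\lesssim\varepsilon|x|$, $|\xi'|\lesssim\varepsilon$ and $\Omega(v,b_c)=0$ imply $|\Omega(W,b_{c_0})|\lesssim(\varepsilon+\delta)\fn$.

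We extend $W$ by letting it go linearly to zero on $[-1,0]$ and $[t_*,t_*+1]$. This adds at most $C(R,\varepsilon)\delta$ to the right side of Eq.~\eqref{lin}. We then use Eq.~\eqref{lin} for $|x|\le R$ and Eq.~\eqref{hardy} for $|x|>R$, where $\rho\zeta^{-2}\le\rho^{1/2}$. The result is
\be\label{loc}
\cL\lesssim C_R\big(\cZ+\varepsilon^{1/2}\cB\big)+e^{-\kappa R/8}\cB+\cE .
\ee

\medskip\noindent{\it Damping of the internal modes.}
Again let $\gamma=\gamma(c_0)$, and let $\tau_j=\lambda_j/\gamma$. For fixed $j$, the bounded pair
\be
{\bf g}=\big({\bf g}_1,\,(-2i\tau_j-c_0\partial_x){\bf g}_1\big),\qquad {\bf g}_1=e^{2i\lambda_j\gamma c_0x}g_j(\gamma x),
\ee
obeys $A_{c_0}{\bf g}=-2i\tau_j{\bf g}$. Since $2\lambda_j>m$, it is $\Omega$-orthogonal to every $b_{c_0}$, and so $\Omega(r^0,{\bf g})=O(\delta\mu)$. For ${\cal J}=\Omega(W,{\bf g})$, Eqs.~\eqref{rb}, \eqref{comm} and \eqref{Weq} give
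\be\label{Jeq}
\dot{\cal J}-2i\tau_j{\cal J}={\cal P}(z)+{\cal O},\qquad \|{\cal O}\|_{L^2_t}\lesssim\varepsilon^{1/2}\cB+\cE .
\ee
Here ${\cal P}=\frac12\int V'''(K_{c})\,\Xi^2{\bf g}_1\,dx$, evaluated at $c=c_0$, is a quadratic form in $z,\bar z$. Its coefficient of $z_j^2$ is $\Gamma_j/2\gamma\neq0$.

We multiply Eq.~\eqref{Jeq} by $\bar z_j^2$ and integrate in time. We have $|z||\dot z_k-i\tau_kz_k|\lesssim\delta\fn$ and $|{\cal J}|\le C(\varepsilon)\|\zeta^2|v|\,\|$, so after an integration by parts the left side is $\cE^2$. A monomial of $\bar z_j^2{\cal P}$ with nonzero frequency is a time derivative up to $O(\delta\fn^2)$, and also gives $\cE^2$. Since $2\lambda_j>\lambda_k$ for all $k$, the only monomials that can have zero frequency are $|z_j|^4$ and $\bar z_j^2z_kz_l$ with $k<j<l$. With $\cZ_j^2=\int|z_j|^4dt$, H\"older's inequality yields
\be
\cZ_j^2\lesssim\varepsilon^{1/2}\cB^2+\cZ\cE+\cE^2+\sum_{k<j}\cZ_k^{1/2}\cZ^{3/2}.
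\ee
By Young's inequality and induction on $j$, we get $\cZ_j^2\le\epsilon_1\cZ^2+C(\epsilon_1)(\varepsilon^{1/2}\cB^2+\cE^2)$ for every $\epsilon_1>0$. Summing over $j$ with $\epsilon_1$ small gives
\be\label{Z}
\cZ\lesssim\varepsilon^{1/4}\cB+\cE .
\ee

\medskip\noindent{\it End of the proof.}
Eqs.~\eqref{vir}, \eqref{loc} and \eqref{Z} combine into $\cB\lesssim(e^{-\kappa R/8}+C_R\,\varepsilon^{1/4})\cB+\cE$. Taking $R$ large and then $\varepsilon$ small, we get $\cB\le\cE$, and then $\cX\le\cE$ by Eq.~\eqref{XB}. For small $\delta$ this means $\cX\le C\delta$, uniformly in $t_*$. Thus
\be
\int_0^\infty\Big(|z|^4+\int\rho|v|^2dx\Big)dt\le C\delta^2 .
\ee
For large $C$, the function $|z|^4+\int\rho(\fe+Cv_1^2)$ is comparable to $\fn^2$, and by Eq.~\eqref{laws} it has a bounded derivative. Being integrable, it tends to zero. By Eq.~\eqref{ct}, $\tc$ has a limit $c_+$, which is also the limit of $c$ and $\dot X$. This proves Eq.~\eqref{main}.

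\medskip\noindent{\it The spectrum of a deformed kink.}
To use the criterion we need to know the spectrum. With $\ell=K''/K'$ and $S=-d/dx+\ell$ we have $H=S^\dag S$. Its partner is
\be
H_1=SS^\dag=-\frac{d^2}{dx^2}+U_1,\qquad U_1=\ell^2-\ell' .
\ee
The eigenvalues of $H_1$ are the $\lambda_j^2$, and $S$ maps a threshold resonance of $H$ into one of $H_1$. The repulsivity hypothesis of Ref.~\cite{kmmv} concerns $U_1$, and it implies $U_1\ge m^2$.

We use instead the classical Riccati test. Suppose that a bounded $C^1$ function $q$ satisfies
\be\label{ric}
\Delta\equiv U_1-m^2-q'-q^2>0 .
\ee
Then there is neither an internal mode nor a threshold resonance. To see this, let $\eta$ be a bounded real solution of $H_1\eta=E\eta$ with $E\le m^2$, and let $\Pi$ be a smooth cutoff at distance $x_1$. Then
\be
\int\big[(\Pi\eta)'-q\,\Pi\eta\big]^2+\int\Delta\,\Pi^2\eta^2=\int\Pi\eta\,(H_1-m^2)(\Pi\eta)\le\int\Pi'^2\eta^2=O(1/x_1),
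\ee
and letting $x_1\to\infty$ gives $\eta=0$.

Now let $\phi=f(\chi)$ be a deformation of the $\phi^4$ model \cite{dd1}. We write its kink as $\tanh x=-\cos\theta$, with
\be
\theta=2\arctan e^x\in(0,\pi),\qquad \sn\equiv\sin\theta=\theta'=\sech\,x,\qquad \cs\equiv\cos\theta .
\ee
The deformed kink is $K=G(\theta)\equiv f^{-1}(-\cos\theta)$. We set $h=G_\theta$ and $a=(\ln h)_\theta$, where the subscript denotes a derivative. Then $K'=h\,\sn$, $V(G(\theta))=\frac12h^2\sn^2$, $\ell=\cs+a\,\sn$, and
\be\label{U1}
U_1=1+a\,\sn\cs+(a^2-a_\theta)\,\sn^2 .
\ee
The choice $q=a\,\sn$ gives
\be\label{logc}
\Delta=1-m^2-2a_\theta\,\sn^2 .
\ee
Hence, {\it under {\rm (A)} and with $m\le1$, the deformed kink is asymptotically stable whenever $(\ln h)_{\theta\theta}<0$.}

\section{The deformed sine-Gordon models}
\label{s3}

We now turn to the three families of Ref.~\cite{blmm}. We write the potentials with absolute values, so that the parameters can be real. Antikinks, and sectors related by a symmetry of the potential, need no separate treatment.

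\subsection{Type-I models}

These models have the potential and kink
\be
V=\frac2{n^2}\tan^2\!\chi\,\big(1-|\sin\chi|^n\big)^2,\qquad K=\arcsin\big(u^{1/n}\big),\qquad u=\tfrac12(1+\tanh x),
\ee
with $n>0$. With $\nu=2/n$ the masses are $m_-=\nu$ and $m_+=1$, and (A) holds with $\sigma=\min(1,n)$. Using $u'=2u(1-u)$ we find
\be
\ell=\Lambda-2u,\qquad \Lambda=\frac{\nu(1-u)}{1-u^\nu},\qquad \Lambda'=2\Lambda(\Lambda u^\nu-u).
\ee

For $n<2$ we have $\nu>1$ and $m=1$, and the convexity of $u^\nu$ gives $\Lambda>1$. We take $q=\Lambda-1$ and write $u=e^{-2\varsigma}$. Then
\be
\Delta=2(\Lambda-1)+4(u-\Lambda^2u^\nu)=2(\Lambda-1)+4u\Big(1-\frac{\nu^2\sinh^2\varsigma}{\sinh^2\nu\varsigma}\Big)>0 .
\ee

For $n>2$ we have $m=\nu<1$ and $\nu<\Lambda<1$. We take $q=\nu(1-2u)-\ell$, and get
\be
\Delta=2\nu(\Lambda-\nu)(1-2u)+4\nu(1-\nu)u^2 .
\ee
This is positive for $u\le1/2$. For $u>1/2$ it exceeds $2\nu(1-\nu)(1-2u+2u^2)>0$.

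Thus, {\it for every $n\ne2$, the type-I kinks have no internal mode and no threshold resonance, and they are asymptotically stable.} The value $n=2$ is the sine-Gordon model, where asymptotic stability fails, so the result is sharp.

The criterion of Ref.~\cite{kmmv} does not apply for $n<1$, where $V$ is not $C^3$. Nor does it apply for $n>4$, since then
$U_1-\nu^2=-(\Lambda-\nu)^2+2u[2-(1+\nu)\Lambda]\sim-\nu^2u^{2\nu}$ as $u\to0$.

\subsection{Type-II models}

Here
\be
V=\frac1{2p^2}|\chi|^{2-2p}\sin^2(|\chi|^p),\qquad K={\rm sign}(p)\,\Theta^{1/p},\qquad \Theta=k\pi+\theta ,
\ee
where the sector is labeled by $k\ge0$ if $p>0$, and by $k\ge1$ if $p<0$. The masses equal $1$, except for the mass $1/p$ at the central minimum. The potential is smooth around the sectors $k\ge1$, and for $k=0$ it obeys (A) with $\sigma=\min(1,2p)$. With $\alpha=1/p-1$ we have $h\propto\Theta^\alpha$, $a=\alpha/\Theta$, and
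\be\label{U1II}
U_1=1+\alpha\frac{\sn\cs}{\Theta}+\alpha(\alpha+1)\frac{\sn^2}{\Theta^2}.
\ee

For $0<p<1$ we have $\alpha>0$ and $m=1$, and Eq.~\eqref{logc} gives $\Delta=2\alpha\sn^2/\Theta^2>0$ in every sector. For $p>1$ and $k=0$ we have $-1<\alpha<0$ and $m=1+\alpha$, and $q=0$ gives
\be
\Delta=-\alpha\Big(1-\frac{\sn\cs}\theta\Big)-\alpha(\alpha+1)\Big(1-\frac{\sn^2}{\theta^2}\Big)>0 .
\ee
So {\it for $0<p<1$ and any $k$, and for $p>1$ and $k=0$, there is no internal mode and no threshold resonance, and the kink is asymptotically stable.}

\medskip\noindent{\it The number of internal modes.}
Apart from the sine-Gordon value $p=1$, the remaining cases are $\alpha<0$ and $k\ge1$, for which $m=1$. Let $b=-\alpha$, and let $hy$ be the solution of $H_1(hy)=hy$ with $y\to1$ as $x\to-\infty$. By Sturm's oscillation theorem, the number of internal modes is the number of zeros of $y$. A threshold resonance would make $y$ bounded.

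We set $\varpi=\Theta^{-2b}\sn$ and $j=-\varpi y_\theta$. By Eq.~\eqref{logc}, the equation for $y$ reads
\be\label{jeq}
j_\theta=\frac{2b\,\varpi}{\Theta^2}\,y,\qquad\text{so that}\qquad \Big(\frac{\Theta^2}{\varpi}j_\theta\Big)_\theta=-\frac{2b}{\varpi}\,j .
\ee
For small $\theta$, $j$ is positive and $O(\theta^2)$. We compare it with $J=\Theta^{-b}\sn$, through ${\cal W}=(\Theta^2J^2/\varpi)(j/J)_\theta$. This function vanishes at $\theta=0$, and
\be
{\cal W}_\theta=-j\Big[\Big(\frac{\Theta^2}{\varpi}J_\theta\Big)_\theta+\frac{2b}{\varpi}J\Big]
=j\,\Theta^b\Big[\Big(\Theta\cot\theta-1-\frac b2\Big)^2+\Theta^2+\frac34b^2-2b-1\Big].
\ee
The last bracket is at least $\pi^2-7/3>0$. Hence $j/J$ increases as long as $j>0$, and therefore on all of $(0,\pi)$. In particular $j\ge C(\pi-\theta)$ near $\pi$, with $C>0$.

Now $y$ grows at most linearly in $x$, that is, logarithmically in $\pi-\theta$. By Eq.~\eqref{jeq}, $j(\pi)$ exists and $j-j(\pi)=o(\pi-\theta)$, so $j(\pi)>0$. Then $y_\theta=-j/\varpi$ shows that $y$ decreases strictly from $1$ to $-\infty$. Also, minimizing Eq.~\eqref{U1II} over $\alpha$ gives $U_1\ge1-\frac14(\cs+\sn/\Theta)^2\ge\frac34-\frac1{4\pi^2}$.

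We conclude that {\it for $p>1$ or $p<0$, and every $k\ge1$, there is exactly one internal mode and no threshold resonance, and}
\be
\frac34-\frac1{4\pi^2}\le\lambda^2<1 .
\ee
In particular $2\lambda>m$, and only the condition $\Gamma\ne0$ remains to be checked.

\medskip\noindent{\it The Fermi golden rule.}
We first compute $\Gamma$ for small $\beta=|\alpha|/k\pi$. Here $a$ and $a_\theta$ are $O(\beta)$, and all the estimates are uniform in $k$. Rescaling the field or $Y$ multiplies $\Gamma$ by a nonzero constant, so we may take $h=1+O(\beta)$ and choose the normalization of $Y$ freely. We write $Y=hy$ and $\varkappa^2=1-\lambda^2$. Then $Ly=\lambda^2y$, where
\be
L=h^{-1}Hh=H_0+2a\,\sn\,(\cs-\partial_x),\qquad H_0=-\partial_x^2+1-2\sn^2 .
\ee
For a field $\chi=G(\vartheta(t,x))$, the left side of Eq.~\eqref{em} equals
\be
h(\vartheta)\big[\ddot\vartheta-\vartheta''+\sin\vartheta\cos\vartheta+a(\vartheta)\big(\dot\vartheta^2-\vartheta'^2+\sin^2\vartheta\big)\big].
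\ee
We put $\vartheta=\theta+ye^{i\lambda t}$ and compare the terms of second order in $y$. This gives $\frac12V'''(K)Y^2+\frac12(H-4\lambda^2)(h_\theta y^2)=hQ$, with
\be
Q=-2\sn\cs\,y^2+a\big[(\varkappa^2-2\sn^2)y^2-y'^2\big]+2a'y(\cs y-y').
\ee
Thus $\Gamma=2\int hQg\,dx$.

The eigenvalue equation of $H_1$ and the inequality $\sup\eta^2\le\|\eta\|\|\eta'\|$ give $\varkappa\le\frac12\int|U_1-1|=O(\beta)$. Also $H-H_0=O(\beta\sn)$, and $H_0\cs=\cs$. On each half line $Y$ is a multiple of a Jost solution, which the Volterra equation compares with $\cs$. Matching the derivatives at $x=0$, where $\cs'=-1$, shows that we can normalize $y$ so that
\be
y=e^{-\varkappa|x|}\big[\cs+O(\beta)\big],\qquad y'+\varkappa\,{\rm sign}(x)\,y=e^{-\varkappa|x|}\big[-\sn^2+O(\beta\sn)\big].
\ee
Hence $y_1=y-\cs$ is $O(\beta(1+|x|))$, $y_1'=O(\beta)$, and $y'^2-\varkappa^2y^2=\sn^4+O(\beta\sn)$. For $g$ we take a fixed multiple of the Jost solution at $+\infty$, so that
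\be
g=g_0+O\big(\beta(1+|x|)\big),\qquad g_0=e^{i\sqrt3x}(i\sqrt3+\cs).
\ee
The term of order zero in $Q$ is
\be
-2\sn\cs^3=\tfrac12(H_0-4)(\sn\cs)=\tfrac12(L-4\lambda^2)(\sn\cs)-a\,\sn^4+O(\beta^2\sn),
\ee
and the first term on the right integrates to zero against $hg$. Collecting the others, we find
\be
\tfrac12\Gamma=\int\big(-4\sn\cs^2y_1-2a\,\sn^2+2a'\cs\big)g_0\,dx+O(\beta^2).
\ee
To eliminate $y_1$ we use
\be
4\sn\cs^2g_0=(H_0-1)\big[e^{i\sqrt3x}\sn(i\sqrt3-\cs)\big],\qquad (H_0-1)y_1=-2a\,\sn+O\big(\beta^2(1+|x|)\big).
\ee
The integral becomes $\int e^{i\sqrt3x}[-4a\,\sn^2\cs+2a'\cs(i\sqrt3+\cs)]dx$. Since $2\sn^2\cs=(\sn^2)'$, an integration by parts gives
\be\label{G1}
\Gamma=4\sqrt3\,i\,{\cal I}+O(\beta^2),\qquad {\cal I}=\int e^{i\sqrt3x}\Big[a\,\sn^2+a'\Big(\cs-\frac i{\sqrt3}\Big)\Big]dx .
\ee
This holds for a general weak deformation with an internal mode. The corresponding coefficient for the double sine-Gordon model was found in Ref.~\cite{cly}.

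Only the part of $a$ that is even in $x$ contributes to ${\rm Re}\,{\cal I}$. With $\Theta_0=(k+\frac12)\pi$ and $a_0=\alpha/\Theta_0$, this part is
\be
\frac{a_0}{1-(\theta-\pi/2)^2/\Theta_0^2}=a_0(1+\tilde a),\qquad 0\le\tilde a\le\frac18,\qquad \int|\tilde a'|\,dx\le\frac14 .
\ee
Using $\int\sn^2dx=2$ and $|\cs-i/\sqrt3|\le2/\sqrt3$, we obtain
\be
\frac{{\rm Re}\,{\cal I}}{a_0}\ge\frac{\sqrt3\,\pi}{\sinh(\sqrt3\,\pi/2)}-\frac14-\frac1{2\sqrt3}>\frac16 .
\ee
Since $|a_0|\ge2\beta/3$, there is an absolute constant $\beta_0>0$ such that $\Gamma\neq0$ whenever $0<|\alpha|\le\beta_0k\pi$.

To go beyond small $\beta$, we fix $k$ and let $\alpha$ range over $(-\infty,0)$, with $h=\Theta^\alpha$; the value $\alpha=-1$ corresponds to $K=\ln\Theta$. The functions $U$ and $V'''(K)=U_\theta/h$ are bounded in $x$ and analytic in $\alpha$. We have shown that on this whole range $\lambda^2$ is a simple isolated eigenvalue with $4\lambda^2>1$. So $\lambda$ and the Jost solutions $Y$ and $g$ are analytic in $\alpha$. For complex $\alpha$ close to a given real value, $Y$ decays at a fixed exponential rate while $g$ grows at an arbitrarily small one. Hence $\Gamma(\alpha)$ is analytic. It does not vanish for small $|\alpha|$, so it has finitely many zeros in any bounded range of $\alpha<0$. Moreover, in such a range only the finitely many sectors with $k<|\alpha|/\pi\beta_0$ can have zeros.

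Therefore, {\it for any $p_0>0$, the type-II kinks with $p\ne1$ and $|p|\ge p_0$ are asymptotically stable, with the possible exception of finitely many pairs $(p,k)$, all with $k\ge1$ and with $p>1$ or $p<0$.}

These results do not follow from repulsivity. For $0<p<1$, Eq.~\eqref{U1II} gives $U_1<1$ near $\theta=\pi$, so Ref.~\cite{kmmv} applies in no sector. When the internal mode is present, Ref.~\cite{cly} requires $U_2=U_1-2(\ln|SY|)''$ to be repulsive, and hence $U_2\ge1$. But the $e^{-|x|}$ tails of $U_1-1$ have opposite signs at the two ends, and those of $U_2-1$ are the same multiplied by $(2\varkappa-1)/(2\varkappa+1)$. So that hypothesis fails whenever $\varkappa\ne1/2$, and in particular for small $\beta$.

\subsection{Type-III models}

The last family is
\be
V=\frac1{2p^2}|\chi|^{2-2p}\cos^2(|\chi|^p),\qquad 0<p<1 .
\ee
Its one-kink solutions are $K=\Theta^{1/p}$, with $\Theta=(k-\frac12)\pi+\theta$ and $k\ge1$. The potential is smooth around these sectors, $m=1$, and Eq.~\eqref{logc} again gives $\Delta=2\alpha\sn^2/\Theta^2>0$. Thus {\it all the type-III one-kinks have no internal mode and no threshold resonance, and they are asymptotically stable.} As before $U_1<1$ near $\theta=\pi$, so none of them is covered by Ref.~\cite{kmmv}.

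The two-kink, a type of solution introduced in Ref.~\cite{bmm}, behaves differently. It crosses the minimum $\chi=0$, where $V''$ diverges and (A) fails. Such minima are known to support half-compact kinks \cite{half}, which here have the form
\be
K_+(x)=\big(\arcsin\tanh x\big)^{1/p}\quad(x>0),\qquad K_+(x)=0\quad(x\le0).
\ee
This function is $C^1$, and for $x>0$ it obeys $K_+''=V'(K_+)$, which is $O(x^{1/p-2})$ and so integrable at the origin. For $p<1/2$ it is a classical solution of Eq.~\eqref{em}. For $1/2\le p<1$ it is a weak solution, with the convention $V'(0)=0$. Solutions whose supports do not overlap can be added, so
\be\label{split}
\chi(t,x)=K_+\big(\gamma(x-x_0-ct)\big)-K_+\big(\gamma(-x-x_0-ct)\big)
\ee
solves Eq.~\eqref{em} for $t\ge0$, for any $x_0\ge0$ and $0\le c<1$.

For $x_0=c=0$ this is the two-kink of Ref.~\cite{blmm}. For $c=0$ and $x_0>0$ it is a continuous family of further static solutions with the same energy. For $x_0=0$ and $c\to0^+$, the initial data tend to those of the two-kink in $H^1\times L^2$. For each $c>0$, however, the field vanishes on an interval of length $2ct$, so its $L^2$ distance to every translate of the two-kink grows without bound. Hence {\it the two-kink is not even orbitally stable, for any $0<p<1$.}

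\section{Final comments}
\label{s4}

We have shown that a kink is asymptotically stable under general finite-energy perturbations if it has no threshold resonance and its internal modes radiate at the second harmonic. No symmetry and no condition on the shape of the Schr\"odinger potential are needed. For deformations of the $\phi^4$ model, Eq.~\eqref{logc} turns this into a concavity test on the deformation function.

For the one-kink solutions of Ref.~\cite{blmm} the question of internal modes is settled. There is exactly one in the type-II sectors $k\ge1$ with $p>1$ or $p<0$, and there is none in any other case. The sine-Gordon members are the only ones with a threshold resonance. All the other kinks without an internal mode are asymptotically stable, and so are those with one, outside a discrete set of parameters. The two-kinks can be split by an arbitrarily small perturbation.

Some questions remain. We have not shown that the exceptional set for type II is empty. The criterion gives no rate of decay, and it covers neither internal modes with $2\lambda\le m$ nor kinks with a threshold resonance, such as that of the $\phi^4$ model itself.

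\end{document}
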